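\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}{Remark}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dimF}{\dim_{\rm F}}
\newcommand{\dimH}{\dim_{\rm H}}

\begin{document}

\begin{center}
{\bf SELF-SIMILAR SETS AND SALEM SETS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

We bound the Fourier decay of arbitrary measures on a self-similar set by controlling the orbit of a frequency modulo $1$. It follows that a self-similar subset of the line or the plane, whose dimension is neither zero nor full, is never a Salem set. No separation condition and no restriction on the contraction ratios is needed. We obtain the same conclusion for self-similar measures, and in every dimension when the rotation group has no free subgroup of rank two. Examples show that the gap between the Fourier and Hausdorff dimensions can be arbitrarily small. Lastly, we prove a conjecture of Lawton on refinement equations with Pisot dilations.

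\vspace{0.4cm}\noindent {\bf Key Words:} Self-similar set, Salem set, Fourier dimension, refinement equation, distribution modulo 1.

\vspace{0.4cm}\noindent {\bf Mathematics Subject Classification (2020):} 28A80, 42A38, 11J71.

\section{Introduction}

A {\it self-similar set} is the nonempty compact solution $K\subset\R^d$ of an equation
\begin{equation}\label{eq:set}
K=\bigcup_{i\in\A}\varphi_i(K),\qquad \varphi_i(x)=A_ix+a_i,\quad A_i=r_iU_i,
\end{equation}
where $\A$ is finite, $0<r_i<1$, $U_i\in O(d)$ and $a_i\in\R^d$. We call the $r_i$ the {\it ratios}, and the group generated by the $U_i$ the {\it rotation group}. The pieces $\varphi_i(K)$ may overlap. For a Borel probability measure $\mu$ we write
$$
\widehat\mu(\xi)=\int e^{-2\pi i\xi\cdot x}\,d\mu(x).
$$
The {\it Fourier dimension} $\dimF\mu$ is the supremum of those $t\in[0,d]$ for which there is a constant $M$ with
\begin{equation}\label{eq:decay}
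|\widehat\mu(\xi)|^2\le M|\xi|^{-t},\qquad \xi\ne0,
\end{equation}
and $\dimF K$ is the supremum of $\dimF\mu$ over all probability measures on $K$. A measure satisfying (\ref{eq:decay}) has finite energies of all orders below $t$, so it vanishes on Borel sets of Hausdorff dimension less than $t$ (see \cite{mattila}). Thus $\dimF K\le\dimH K$. When equality holds, $K$ is a {\it Salem set}.

Salem \cite{salem} constructed such sets of every dimension in $(0,1)$ by a Cantor construction whose data are random and change from step to step. Other examples come from Brownian motion \cite{kahane}, from random recursive constructions \cite{bluhm,ss}, and from Diophantine approximation \cite{fh,kaufman}. Fourier decay on self-similar sets has been studied since Erd\H{o}s \cite{erdos}; see the survey \cite{sahlsten}. The work of Li and Sahlsten \cite{ls}, Br\'emont \cite{bremont}, and Varj\'u and Yu \cite{vy} shows that, on the line, the complete absence of decay is an arithmetic phenomenon tied to Pisot numbers. Solomyak \cite{solomyak} obtained positive Fourier dimension for all ratios outside a set of dimension zero. So decay is the rule, and it remains to ask whether it can be optimal: {\it can a self-similar set of intermediate dimension be a Salem set?} To our knowledge, this has been open even on the line.

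The question has two difficulties. First, the familiar additive obstruction is usually absent. If $K\subset\R$ consists of $N\ge2$ disjoint pieces with equal ratios, then $K+K$ is generated by at most $N(N+1)/2$ maps. Hence $\dimH(K+K)<2\dimH K$, and $K$ is not Salem when $\dimH K\le1/2$. But as soon as some $\log r_i/\log r_j$ is irrational, Peres and Shmerkin \cite{ps} showed that $\dimH(K+K)=\min\{1,2\dimH K\}$, exactly as for a Salem set. Second, every measure on $K$ has to be considered, and a general measure satisfies no functional equation.

Our starting point is the method of Dubickas and Xu \cite{dx}. The Fourier transform of a refinable function is a product $\prod_{j\ge1}H(\lambda^{-j}\xi)$. They chose a frequency whose orbit under multiplication by $\lambda$ stays away from the zeros of $H$ modulo $1$, and so ruled out decay faster than every power. Here we have to beat one specific power, the one given by mean square estimates. For this we push a sparse part of the orbit towards the integers, where the corresponding factors are largest. This answers the question in dimensions one and two.

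\begin{theorem}\label{th:main}
Let $d\in\{1,2\}$, and let $K\subset\R^d$ be a self-similar set with $0<\dimH K<d$. Then
$$
\dimF K<\dimH K.
$$
\end{theorem}

The choice of frequencies is made in Theorem \ref{th:weight}, which concerns an arbitrary finite set of vectors and does not involve self-similarity.

\begin{remark}
Under the open set condition, a self-similar set of dimension $0$ is a point, and one of dimension $d$ has interior points \cite{schief}. So a self-similar set in $\R$ or $\R^2$ with the open set condition is Salem if and only if it is a point or has nonempty interior. Overlapping sets of dimension $d$ with empty interior are not treated here.
\end{remark}

Section 2 states the results on measures, higher dimensions and Pisot dilations. Theorem \ref{th:main} is proved in Section 3, and the remaining proofs occupy Sections 4 and 5.

\section{Self-Similar Measures and Refinable Functions}

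We begin with the measures naturally carried by the set (\ref{eq:set}).

\begin{definition}
Given weights $p_i>0$ with sum $1$, the associated self-similar measure is the probability measure $\nu$ satisfying $\nu=\sum_{i\in\A}p_i\,\nu\circ\varphi_i^{-1}$.
\end{definition}

Its dimension is well defined by the following theorem of Feng and Hu, which allows overlaps.

\begin{theorem}{\rm (\cite{fenghu})}\label{th:fh}
For every self-similar measure $\nu$ on $\R^d$ there is a number $\dim\nu$ such that $\log\nu(B(x,\rho))/\log\rho\to\dim\nu$ as $\rho\to0$, for $\nu$-almost every $x$.
\end{theorem}

The number $\dim\nu$ can be much smaller than $\dimH K$, so the next statement is not contained in Theorem \ref{th:main}.

\begin{theorem}\label{th:measure}
Let $d\in\{1,2\}$, and let $\nu$ be a self-similar measure on $\R^d$ with $0<\dim\nu<d$. Then $\dimF\nu<\dim\nu$.
\end{theorem}

The gap in Theorem \ref{th:main} must depend on the set. This follows from a version of the moment method of Salem \cite{salem}.

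\begin{proposition}\label{pr:near}
For $0<\varepsilon<s<1$ there is a self-similar set $K\subset\R$ with
$$
s-\varepsilon<\dimF K<\dimH K\le s.
$$
\end{proposition}

The restriction $d\le2$ enters only through the structure of the rotation group.

\begin{theorem}\label{th:high}
Theorems \ref{th:main} and \ref{th:measure} hold for every $d\ge1$, provided that the rotation group contains no free subgroup of rank two.
\end{theorem}

Next we consider the other extreme, where there is no decay at all. Let $\lambda>1$, let $d_0,\ldots,d_N$ be distinct real numbers, and let $c_0,\ldots,c_N$ be nonzero complex numbers with sum $\lambda$. The refinement equation
\begin{equation}\label{eq:ref}
f(x)=\sum_{j=0}^Nc_jf(\lambda x-d_j)
\end{equation}
has a unique compactly supported distribution solution with $\widehat f(0)=1$. It is given by
\begin{equation}\label{eq:prod}
\widehat f(\xi)=\prod_{k\ge1}H(\lambda^{-k}\xi),\qquad H(\xi)=\lambda^{-1}\sum_{j=0}^Nc_je^{-2\pi id_j\xi}.
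\end{equation}
For positive $c_j$ it is a self-similar measure. Recall that a {\it Pisot number} is an algebraic integer $\lambda>1$ whose other conjugates have modulus less than $1$. For irrational Pisot $\lambda$, Erd\H{o}s \cite{erdos} proved that the transform of the Bernoulli convolution does not tend to zero. Dai, Feng and Wang \cite{dfw} extended this to all equations (\ref{eq:ref}) with $d_j\in\Z$, and Lawton \cite{lawton} conjectured the same for $d_j\in\Z[\lambda]$. As in \cite{dx}, the task is to find an orbit that misses the zeros of $H$.

\begin{theorem}\label{th:pisot}
Let $\lambda$ be an irrational Pisot number, and let all $d_j$ lie in $\Q(\lambda)$. Then $\widehat f(\xi)$ does not tend to $0$ as $\xi\to\infty$. In particular, $f$ is not an integrable function.
\end{theorem}

Our proof of Theorem \ref{th:main} needs many different compositions of the $\varphi_i$ with the same linear part. When the $U_i$ generate a free group freely, there are none. This suggests the following, which we are unable to prove.

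\begin{conjecture}
For each $d\ge3$ there is a self-similar Salem set $K\subset\R^d$ with $0<\dimH K<d$.
\end{conjecture}

\begin{remark}
Similarities cannot be replaced by affine contractions in Theorem \ref{th:main}. The arc $\{(x,x^2):0\le x\le1\}$ is a Salem set because of its curvature. It is the union of its images under $(x,y)\mapsto(x/2,y/4)$ and $(x,y)\mapsto((x+1)/2,(y+2x+1)/4)$.
\end{remark}

\section{Proof of Theorem \ref{th:main}}

We first show that Fourier decay limits how often two points can differ by a short sum of vectors from a small set. For a finite set $E\subset\R^d$ and an integer $h\ge0$, let $E_h$ be the set of sums of at most $h$ elements of $E\cup(-E)$, with repetitions allowed.

\begin{theorem}\label{th:weight}
Let $0<t<\tau<d$ and $0<\Delta<1$, and let $E\subset\R^d$ be a finite set with
\begin{equation}\label{eq:small}
49^{\#E}<\Delta^{\tau-d}.
\end{equation}
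Then there is $\delta\in[\Delta^2,\Delta)$ such that, for every $h\ge0$ and every probability measure $\mu$ satisfying (\ref{eq:decay}),
$$
(\mu\times\mu)\{(x,y):{\rm dist}(x-y,E_h)\le\delta\}\le CM(4/3)^h\delta^t.
$$
Here $C$ depends only on $d$, $t$ and $\tau$.
\end{theorem}

\begin{proof}
Put $D=\#E$ and
$$
P(y)=\sum_{m\in\Z}(3/4)^{|m|}e^{2\pi imy}=\frac{7}{25-24\cos2\pi y},\qquad
\Pi(\xi)=\prod_{v\in E}P(\xi\cdot v).
$$
The weight $\Pi$ favours those $\xi$ for which the numbers $\xi\cdot v$ are close to integers. It satisfies $7^{-D}\le\Pi\le7^D$.

We choose a scale at which $\Pi$ is not concentrated on low frequencies. Let $F(y)=\int_{|\xi|\le y}\Pi(\xi)\,d\xi$. The function $F(y)y^{-\tau}$ is continuous and tends to $0$ as $y\to0$, so it attains its maximum over $(0,\Delta^{-2}]$ at some point $X$. Comparing its values at $X$ and at $\Delta^{-2}$ gives
$$
7^DX^{d-\tau}\ge7^{-D}\Delta^{-2(d-\tau)}.
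$$
By (\ref{eq:small}), $X>\Delta^{-1}$. Hence $\delta=1/X$ lies in $[\Delta^2,\Delta)$. Since $F(y)\le(y/X)^\tau F(X)$ for $y\le X$, integration by parts yields
\begin{equation}\label{eq:low}
\int_{|\xi|\le X}|\xi|^{-t}\Pi(\xi)\,d\xi
=X^{-t}F(X)+t\int_0^XF(y)y^{-t-1}dy\le\frac{\tau}{\tau-t}\,\delta^tF(X).
\end{equation}

Now define
$$
W(x)=\sum_{m\in\Z^E}(3/4)^{\sum_v|m_v|}\exp\Big(-\delta^{-1}\Big|x-\sum_{v\in E}m_vv\Big|\Big).
$$
The Fourier transform of $\exp(-|x|/\delta)$ is the Poisson kernel
$$
\psi(\xi)=C_d\,\delta^d(1+4\pi^2\delta^2|\xi|^2)^{-(d+1)/2},
$$
where $C_d>0$. Therefore $W(x)=\int\Pi(\xi)\psi(\xi)e^{2\pi i\xi\cdot x}d\xi$, and
$$
\iint W(x-y)\,d\mu(x)\,d\mu(y)=\int|\widehat\mu|^2\,\Pi\,\psi\,d\xi\le M\int|\xi|^{-t}\,\Pi\,\psi\,d\xi.
$$
The range $|\xi|>X$ contributes at most $\delta^tW(0)$ to the last integral. On $|\xi|\le X$ the function $\psi$ is comparable to $\delta^d$, with constants depending only on $d$. So $\delta^dF(X)=O(W(0))$, and by (\ref{eq:low}) this range contributes $O(\delta^tW(0))$ as well. Thus
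\begin{equation}\label{eq:upper}
\iint W(x-y)\,d\mu(x)\,d\mu(y)\le C'M\delta^tW(0),\qquad C'=C'(d,t,\tau).
\end{equation}

Shifting one summation index shows that $W(x\pm v)\ge\frac34W(x)$ for all $x\in\R^d$ and $v\in E$. Also $W(x+z)\ge e^{-1}W(x)$ for $|z|\le\delta$. So $W(x)\ge e^{-1}(3/4)^hW(0)$ whenever ${\rm dist}(x,E_h)\le\delta$. As $W$ is positive, the theorem follows from (\ref{eq:upper}).
\end{proof}

\begin{remark}
Averaging against $\Pi$ takes the place of the nested intervals in \cite{dx}. The use of such a weight is borrowed from the resonance method for large values of $L$-functions \cite{sound}, in particular from its version with long resonators of product form \cite{amm}. Linear relations among the elements of $E$ are harmless, because they are absorbed in $W(0)$.
\end{remark}

We turn to the system (\ref{eq:set}), with $d$ arbitrary. For a word $w=w_1\ldots w_n$, let $\varphi_w=\varphi_{w_1}\circ\cdots\circ\varphi_{w_n}$, and let $A_w$ and $r_w$ be its linear part and ratio. Write $w|p=w_1\ldots w_p$, $r_-=\min r_i$ and $r_+=\max r_i$. Let $\beta(n)$ count the distinct matrices $A_w$ with $|w|\le n$, including the identity. The system has {\it polynomial growth} if
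\begin{equation}\label{eq:growth}
\beta(n)\le C_0n^\kappa,\qquad n\ge1,
\end{equation}
for some $C_0$ and some integer $\kappa\ge1$.

This holds whenever the rotation group has an abelian subgroup of finite index. Indeed, scalars commute with all matrices, so the finitely generated group $\langle A_i\rangle$ then has such a subgroup too, and its word balls grow polynomially. Since $O(1)$ is finite and $SO(2)$ is abelian, {\it every system with $d\le2$ has polynomial growth.} The property is preserved when we pass to all compositions of a fixed length.

A {\it pairing} consists of a nonempty set $\B\subset\A$ and a map $i\mapsto i'$ of $\B$ into itself such that
$$
A_{i'}=A_i,\qquad b_i:=a_{i'}-a_i\ne0.
$$
Given $\theta>0$, a word of length $n$ is {\it $\theta$-rich} if at least $\theta n$ of its letters lie in $\B$. If $w_p\in\B$, put
$$
v_p(w)=A_{w|(p-1)}b_{w_p}.
$$
Suppose that $w^T$ arises from $w$ by replacing $w_p$ with $w_p'$ for all $p$ in a set $T$ of such positions. No linear part changes, so
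\begin{equation}\label{eq:switch}
\varphi_{w^T}(y)=\varphi_w(y)+\sum_{p\in T}v_p(w),\qquad y\in\R^d.
\end{equation}
The first lemma says that only a small part of $K$ comes from words that are not rich.

\begin{lemma}\label{le:pair}
Suppose that $K$ is generated by a system of polynomial growth and that $s=\dimH K>0$. Then $K$ is generated by a system of polynomial growth with a pairing such that, for some $\theta>0$ and all $n\ge1$,
\begin{equation}\label{eq:poor}
\sum_{w\in\A^n\ {\rm not}\ \theta\text{-}{\rm rich}}r_w^{s/2}\le(3/4)^n.
\end{equation}
\end{lemma}

\begin{proof}
Choose $m$ with $\beta(m)r_+^{ms/2}\le1/4$. Replace the system by the set of distinct maps $\varphi_w$ with $|w|=m$, and call the new index set $\A$. Let $\B$ consist of the maps that share their linear part with another map. At most $\beta(m)$ maps lie outside $\B$, where $\beta$ refers to the original system. So $\sum_{i\notin\B}r_i^{s/2}\le1/4$. If $\B$ were empty, this would give $\dimH K\le s/2$. Thus $\B$ is nonempty, and choosing a partner for each of its elements gives a pairing.

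Take $\gamma\in(0,1)$ with $\gamma\sum_{i\in\B}r_i^{s/2}\le1/4$, and $\theta>0$ with $\gamma^{-\theta}\le3/2$. The sum in (\ref{eq:poor}) is at most
$$
\gamma^{-\theta n}\Big(\sum_{i\notin\B}r_i^{s/2}+\gamma\sum_{i\in\B}r_i^{s/2}\Big)^n\le(3/4)^n.
$$
\end{proof}

Next we mark some positions in each rich word. They will lie in short windows that are far apart. A window of length $\ell$ allows exponentially many switches, but they involve only polynomially many vectors $v_p(w)$.

\begin{lemma}\label{le:cube}
Consider a system of polynomial growth with a pairing, and let $\theta>0$ and $0<\tau<d$. There is an integer $L\ge1$ such that the following holds for all large $k$. Put
$$
n=kL,\qquad \Delta=\tfrac12\,r_-^n\min_{i\in\B}|b_i|.
$$
There are positive integers $J$ and $Q$ with
\begin{equation}\label{eq:gain}
(9/8)^J\ge2^kQ^2,
\end{equation}
a partition of the $\theta$-rich words of length $n$ into at most $Q$ classes, and for each such word $w$ a set $S(w)$ of $J$ positions with letters in $\B$, such that:

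(A) Each class has a set $E$ satisfying (\ref{eq:small}) which contains $v_p(w)$ for all $w$ in the class and all $p\in S(w)$.

(B) The $2^J$ sums $\sum_{p\in T}v_p(w)$, $T\subset S(w)$, are at mutual distance at least $\Delta$.

(C) For $T\subset S(w)$, the word $w^T$ is $\theta$-rich and $S(w^T)=S(w)$.
\end{lemma}

\begin{proof}
Fix an integer $g\ge1$ with $r_+^g\max|b_i|\le\frac13\min|b_i|$. Set $L=\ell^{\kappa+1}$, where the integer $\ell$ is so large that
\begin{equation}\label{eq:ell}
49^{C_0\#\A/\ell}<r_-^{\tau-d},\qquad (9/8)^{\theta\ell/g}\ge3\beta(L)^2.
\end{equation}
This is possible because $r_-^{\tau-d}>1$ and $\beta(L)$ is bounded by a polynomial in $\ell$.

The positions $1,\ldots,n$ are the disjoint union of the $\ell^\kappa$ sets
$$
I_q=\bigcup_{j=0}^{k-1}\{jL+q\ell+1,\ldots,jL+(q+1)\ell\},\qquad 0\le q<\ell^\kappa.
$$
Let $w$ be $\theta$-rich. Some $I_q$ contains at least $\theta n/\ell^\kappa=\theta\ell k$ positions with letters in $\B$. Take the least such $q$. List these positions in increasing order and keep every $g$th one, beginning with the first. Let $S(w)$ consist of the first $J=\lceil\theta\ell k/g\rceil$ positions kept. This rule depends only on which positions carry letters in $\B$, so (C) holds.

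Define the class of $w$ by the number $q$ and the matrices
$$
G_j=A_{w|(jL+q\ell)},\qquad 0\le j<k.
$$
There are at most $\beta(L)$ choices for $G_0$, and at most $\beta(L)$ choices for $G_{j+1}$ once $G_j$ is known. So we may take $Q=\ell^\kappa\beta(L)^k$. By (\ref{eq:ell}), $(9/8)^J\ge3^k\beta(L)^{2k}$, which gives (\ref{eq:gain}) for large $k$.

For a given class, put
$$
E=\{G_jA_ub_i:\ 0\le j<k,\ |u|<\ell,\ i\in\B\}.
$$
This set contains all the required vectors, and
$$
\#E\le k\beta(\ell)\#\A\le C_0\#\A\cdot n/\ell.
$$
The first inequality in (\ref{eq:ell}) is strict, and $\Delta$ is a constant multiple of $r_-^n$. So (\ref{eq:small}) holds for large $k$. This proves (A).

Finally, if $p<p^*$ lie in $S(w)$, then $p^*\ge p+g$, so $|v_{p^*}(w)|\le|v_p(w)|/3$ by the choice of $g$. Let $p$ be the first position at which two subsets of $S(w)$ differ. The corresponding sums are at distance at least $(1-\frac13-\frac19-\cdots)|v_p(w)|=|v_p(w)|/2\ge\Delta$. This proves (B).
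\end{proof}

For a $\theta$-rich word $w$ of length $n$ and $x\in\R^d$, we call the $2^J$ points
$$
x+\sum_{p\in T}v_p(w),\qquad T\subset S(w),
$$
the {\it vertices} of $(w,x)$. For $G\subset\R^d$, let $V_G(w,x)$ be the proportion of these vertices lying in $G$. If $w$ is not $\theta$-rich, put $V_G(w,x)=0$.

\begin{lemma}\label{le:gap}
In the setting of Lemma \ref{le:cube}, put
$$
\eta=\frac{\log2}{2L\log(1/r_-)}.
$$
Let $G\subset\R^d$ be compact, and let $\mu$ satisfy (\ref{eq:decay}) with $0<t<\tau$. Suppose that for every large $k$ there is a random pair $(w,x)\in\A^{kL}\times\R^d$ such that $x$ has distribution $\mu$ and ${\bf E}\,V_G(w,x)\ge1/2$. Then
$$
t\le\overline{\dim}_{\rm B}\,G-\eta,
$$
where $\overline{\dim}_{\rm B}$ denotes upper box dimension.
\end{lemma}

\begin{proof}
Fix $\sigma>\overline{\dim}_{\rm B}\,G$. The constants $C_1,C_2,\ldots$ below do not depend on $k$. There is a class $\Omega$ with
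$$
{\bf E}\big(V_G(w,x)\,{\bf 1}_{w\in\Omega}\big)\ge\frac1{2Q}.
$$
Let $E$ be the set attached to $\Omega$ by (A), and take $\delta\in[\Delta^2,\Delta)$ from Theorem \ref{th:weight}. Partition $G$ into Borel sets $Z_1,\ldots,Z_R$ of diameter at most $\delta$, with $R\le C_1\delta^{-\sigma}$.

Let $X_j$ be the event that $w\in\Omega$ and some vertex of $(w,x)$ lies in $Z_j$. By (B), each $Z_j$ contains at most one vertex. Hence
$$
\sum_{j=1}^R{\bf P}(X_j)\ge\frac{2^J}{2Q},
$$
and at most $2^J$ of the events $X_j$ occur together.

Take an independent copy $(\tilde w,\tilde x)$ of $(w,x)$. If the same event $X_j$ occurs for both pairs, then ${\rm dist}(x-\tilde x,E_{2J})\le\delta$ by (A). The number of such indices $j$ is at most $2^J$, and its expectation is $\sum_j{\bf P}(X_j)^2$. By the Cauchy--Schwarz inequality,
$$
{\bf P}\big({\rm dist}(x-\tilde x,E_{2J})\le\delta\big)\ge2^{-J}\sum_{j=1}^R{\bf P}(X_j)^2\ge\frac{2^J}{4Q^2R}.
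$$
By Theorem \ref{th:weight}, the left side is at most $C_2(16/9)^J\delta^t$. Together with (\ref{eq:gain}), this gives
$$
2^k\le(9/8)^JQ^{-2}\le C_3\,\delta^{t-\sigma}.
$$
Since $\delta<1$ and $k$ is arbitrarily large, we must have $t<\sigma$. Then $\delta\ge\Delta^2$ gives $2^k\le C_4\,r_-^{-2kL(\sigma-t)}$. Letting $k\to\infty$, we obtain $\sigma-t\ge\eta$. As $\sigma$ was arbitrary, the lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We use only that the system has polynomial growth. Put $s=\dimH K$ and $\tau=(s+d)/2$. By a theorem of Falconer \cite{falconer}, every self-similar set, with or without overlaps, satisfies $\overline{\dim}_{\rm B}\,K=\dimH K$. Take the system and the number $\theta$ from Lemma \ref{le:pair}, and then $L$ and $\eta$ from Lemmas \ref{le:cube} and \ref{le:gap}. These choices do not involve any measure.

Let $\mu$ be a probability measure on $K$ satisfying (\ref{eq:decay}) with $s/2<t\le s$. Let $Y_n$ be the union of the sets $\varphi_w(K)$ over the words of length $n$ that are not $\theta$-rich. By (\ref{eq:poor}), the set $\bigcap_m\bigcup_{n\ge m}Y_n$ has Hausdorff dimension at most $s/2$. It is therefore $\mu$-null, and $\mu(Y_n)\to0$.

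Choose $x$ with distribution $\mu$, and let $w$ be the lexicographically first word of length $n=kL$ with $x\in\varphi_w(K)$. If $x\notin Y_n$, then $w$ is $\theta$-rich, and by (\ref{eq:switch}) every vertex of $(w,x)$ lies in $K$. So ${\bf E}\,V_K(w,x)\ge1-\mu(Y_n)\ge1/2$ for large $k$. Lemma \ref{le:gap} with $G=K$ gives $t\le s-\eta$. Consequently,
$$
\dimF K\le\max\{s/2,\,s-\eta\}<s.
$$
\end{proof}

\section{Proofs of Theorem \ref{th:measure} and Proposition \ref{pr:near}}

For a self-similar measure we apply Lemma \ref{le:gap} to a set of typical points in place of $K$. The switches must then preserve the measure.

\begin{proof}[Proof of Theorem \ref{th:measure}]
Again we use only polynomial growth. Put $s=\dim\nu$ and $\tau=(s+d)/2$. Since $\dimH K\ge s>0$, the proof of Lemma \ref{le:pair} gives two distinct compositions of the same length $m$ with the same linear part. Replace the system by all compositions of length $m$, with the product weights.

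Take $\theta>0$ smaller than the weights of these two maps. List each of them twice, once with weight $\theta$ and once with the rest of its weight. None of this changes $\nu$ or destroys polynomial growth. Let $\B$ consist of the two letters of weight $\theta$ just created, and let the pairing interchange them. Take $L$ and $\eta$ from Lemmas \ref{le:cube} and \ref{le:gap}.

Let $\varepsilon>0$. By Theorem \ref{th:fh}, there are $c>0$ and a compact set $G$ with $\nu(G)\ge3/4$ such that $\nu(B(x,\rho))\ge c\rho^{s+\varepsilon}$ for all $x\in G$ and $0<\rho\le1$. Counting disjoint balls centred in $G$ gives $\overline{\dim}_{\rm B}\,G\le s+\varepsilon$.

Choose letters $w_1,w_2,\ldots$ independently according to the weights. Then $x=\lim_{j\to\infty}\varphi_{w_1\ldots w_j}(0)$ has distribution $\nu$. Put $w=w_1\ldots w_{kL}$. Each letter lies in $\B$ with probability $2\theta$, so $w$ is $\theta$-rich with probability tending to $1$.

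Number the positions of $S(w)$ from $1$ to $J$, and fix a subset of $\{1,\ldots,J\}$. By (C), switching the corresponding letters is an involution of the set of sequences with $\theta$-rich $w$. It preserves probability, because the two letters in $\B$ have equal weights. By (\ref{eq:switch}), it moves $x$ to the corresponding vertex. Averaging over all subsets, we get
$$
{\bf E}\,V_G(w,x)={\bf P}(w\mbox{ is $\theta$-rich and }x\in G)\ge1/2
$$
for large $k$. So, by Lemma \ref{le:gap}, if $\nu$ satisfies (\ref{eq:decay}) with $0<t<\tau$, then $t\le s+\varepsilon-\eta$. The number $\eta$ does not depend on $\varepsilon$, and $\tau>s$. Hence $\dimF\nu\le\max\{0,s-\eta\}<s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:near}]
Choose an integer $p\ge1$ with $2(ps-2)/(2p+1)>s-\varepsilon$. For an integer $b>p$, put $N=\lfloor b^s\rfloor$ and $\sigma=\log(N/p)/\log b$. Since $\sigma\to s$ as $b\to\infty$, we can fix $b$ with
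\begin{equation}\label{eq:b}
\frac{2(p\sigma-2)}{2p+1}>s-\varepsilon.
\end{equation}
For $u\in[0,1]^N$, let $K_u\subset[0,1]$ be generated by the maps $x\mapsto(x+u_i)/b$, and let $\nu_u$ be the self-similar measure with equal weights. Then $\dimH K_u\le\log N/\log b\le s$, and
$$
\widehat{\nu_u}(\xi)=\prod_{j\ge1}h(b^{-j}\xi u),\qquad h(y)=\frac1N\sum_{l=1}^Ne^{-2\pi iy_l}.
$$

The frequencies of the trigonometric polynomial $|h|^{2p}$ have coordinates of modulus at most $p<b$. So a relation $\sum_jb^jm^{(j)}=0$ among such frequencies forces every $m^{(j)}$ to vanish. It follows that
$$
\int_{[0,1]^N}\prod_{j=0}^{n-1}|h(b^jy)|^{2p}dy=\Big(\int_{[0,1]^N}|h|^{2p}dy\Big)^n\le(p!\,N^{-p})^n\le b^{-p\sigma n}.
$$
Let $b^n\le|\xi|<b^{n+1}$ with $n\ge0$. Keep the first $n$ factors of $\widehat{\nu_u}(\xi)$ and substitute $y=b^{-n}\xi u$. The new variable ranges over a cube of side at least $1$, so periodicity gives
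$$
\int_{[0,1]^N}|\widehat{\nu_u}(\xi)|^{2p}du\le2^Nb^{-p\sigma n}\le2^Nb^{p\sigma}|\xi|^{-p\sigma}.
$$
By Fubini's theorem, there is $u$ with
$$
\int_{|\xi|\ge1}|\widehat{\nu_u}(\xi)|^{2p}|\xi|^{p\sigma-2}d\xi<\infty.
$$
The function $\widehat{\nu_u}$ has Lipschitz constant at most $2\pi$. So its modulus is at least $|\widehat{\nu_u}(\xi)|/2$ on an interval of length $|\widehat{\nu_u}(\xi)|/(2\pi)$ around $\xi$. Thus $|\widehat{\nu_u}(\xi)|^{2p+1}=O(|\xi|^{2-p\sigma})$ for $|\xi|\ge2$. By (\ref{eq:b}), $\dimF K_u>s-\varepsilon$. Theorem \ref{th:main} gives $\dimF K_u<\dimH K_u$.
\end{proof}

\section{Proofs of Theorem \ref{th:high} and Theorem \ref{th:pisot}}

\begin{proof}[Proof of Theorem \ref{th:high}]
By the Tits alternative \cite{tits}, a finitely generated linear group with no free subgroup of rank two has a solvable subgroup of finite index. Let $\Gamma$ be such a subgroup of the rotation group. Its closure in $O(d)$ is a compact solvable Lie group. The identity component of this closure is a torus and has finite index. So the rotation group has an abelian subgroup of finite index, and (\ref{eq:growth}) holds. The proofs of Theorems \ref{th:main} and \ref{th:measure} used the assumption $d\le2$ only to obtain (\ref{eq:growth}).
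\end{proof}

For the last proof we need a theorem of Evertse, Schlickewei and Schmidt \cite{ess}: if $\Gamma\subset{\bf C}^*$ is a group of finite rank and $\alpha_1,\ldots,\alpha_m\in{\bf C}^*$, then the equation $\alpha_1z_1+\cdots+\alpha_mz_m=1$ has only finitely many solutions in $\Gamma^m$ for which no nonempty subsum on the left vanishes.

\begin{proof}[Proof of Theorem \ref{th:pisot}]
Let $n\ge2$ be the degree of $\lambda$. We regard $\Q(\lambda)\subset\R$ as an $n$-dimensional vector space over $\Q$.

We first show that the zeros of $H$ in $\Q(\lambda)$ lie on finitely many affine lines. The group $\Gamma=\{e^{2\pi iy}:y\in\Q(\lambda)\}$ has finite rank. Suppose that $H(\zeta)=0$ with $\zeta\in\Q(\lambda)$. Take a minimal nonempty vanishing subsum of $\sum_jc_je^{-2\pi id_j\zeta}$. It has at least two terms. Divide it by one of its terms and apply the theorem just quoted. There are finitely many possible subsums, so for some $j\ne l$ the number $e^{2\pi i(d_j-d_l)\zeta}$ lies in a fixed finite set. Hence $\zeta$ lies in one of finitely many progressions $\zeta_0+(d_j-d_l)^{-1}\Z$, which proves the claim.

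Choose an integer $q\ge1$ with $qd_j\in\Z[\lambda]$ for all $j$. For an integer $X\ge2$, put
$$
\Omega_X=\Big\{q\sum_{l=0}^{n-1}m_l\lambda^l:\ m_l\in\{1,\ldots,X\}\Big\}.
$$
This set consists of $X^n$ positive numbers. Let $\vartheta<1$ be an upper bound for $1/\lambda$ and for the moduli of the other conjugates of $\lambda$. Let $\xi\in\Omega_X$. For $k\ge0$, the trace of $d_j\xi\lambda^k$ is an integer, so $d_j\xi\lambda^k$ is within $O(X\vartheta^k)$ of an integer. For $k<0$ we have $d_j\xi\lambda^k=O(X\vartheta^{|k|})$. Since $H(0)=1$,
\begin{equation}\label{eq:tail}
|H(\lambda^k\xi)-1|\le CX\vartheta^{|k|},\qquad k\in\Z,
\end{equation}
with $C$ independent of $X$, $\xi$ and $k$. In particular, $H(\lambda^k\xi)$ can vanish only when $|k|=O(\log X)$.

Fix such a $k$. Multiplication by $\lambda^k$ is an invertible linear map of $\Q(\lambda)$, and an affine line contains at most $X$ points of $\Omega_X$. So $H(\lambda^k\xi)=0$ for only $O(X)$ points $\xi\in\Omega_X$, uniformly in $k$. Altogether $O(X\log X)$ points are excluded, and this is less than $X^n$ for large $X$. We can therefore fix $X$ and $\xi\in\Omega_X$ with $H(\lambda^k\xi)\ne0$ for every $k\in\Z$.

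By (\ref{eq:tail}), the product $\prod_{k\in\Z}H(\lambda^k\xi)$ converges absolutely, and its value is nonzero. By (\ref{eq:prod}), it equals $\lim_{m\to\infty}\widehat f(\lambda^m\xi)$. So $\widehat f$ does not tend to $0$, and the Riemann--Lebesgue lemma shows that $f$ is not integrable.
\end{proof}

\end{document}
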